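# The fluctuations of the independence number of sparse random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fluctuations of the independence number of $G(n,m)$ and $G(n,p)$ for every average degree $d\to\infty$ with $d\le\sqrt n$. In both models the independence number is asymptotically the integer part of a Gaussian variable. The variance of this Gaussian is $32n(\log d)^4/d^4$ in $G(n,m)$ and $8n(\log d)^2/d^3$ in $G(n,p)$. In particular, for $m/n\to\infty$, two-point concentration holds in $G(n,m)$ if and only if $m\gg n^{5/4}\log n$. This answers the questions of Bohman and Hofstad on the extent of concentration in both models.

## 1. Introduction

For constant $p$, the independence number $\alpha(G(n,p))$ is concentrated on two consecutive values (Matula [15], Bollobás and Erdős [4]). Akhmejanova and Kozhevnikov [1] recently extended this to largest induced subgraphs from any class admitting sparse vertex deletion. They also showed that their theorem can fail when $p\to0$. In sparse graphs the extent of concentration has been open even for independent sets. The best previous results are as follows.

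* Bohman and Hofstad [2, 3] proved two-point concentration of $\alpha(G(n,p))$ for $p\gg(\log n/n)^{2/3}$, and of $\alpha(G(n,m))$ for $m>n^{5/4+\epsilon}$. They also found the order of the fluctuations of $\alpha(G(n,p))$ for $p>n^{-3/4+\epsilon}$.
* Sah and Sawhney (see [2]) showed that for $1/n\ll p\ll(\log n/n)^{2/3}$ there is some $q\in[p,2p]$ for which $\alpha(G(n,q))$ is not concentrated on fewer than $\log(np)/(2np^{3/2})$ values.
* For average degree $d\le n^{1/4}$, the best upper bound on the fluctuations that I know is $O(\sqrt{n\log d/d})$, from Talagrand's inequality.

Bohman and Hofstad [3, §1.2] ask for the extent of concentration for $m<n^{5/4}$ and for $p<n^{-3/4}$. They give arguments both for and against two-point concentration in $G(n,m)$ below $n^{5/4}$. One argument in favour is the theorem of Ding, Sly and Sun [8] that the fluctuations are bounded in random regular graphs of large constant degree. They note that bounded concentration had not been ruled out even at $m=n\log n$. We settle these questions.

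**Theorem 1.** *Let $d=d(n)\to\infty$ with $d\le\sqrt n$. Let either*

$$G=G(n,m),\quad d=\frac{2m}{n},\quad \sigma_n^2=\frac{32\,n(\log d)^4}{d^4},$$

*or*

$$G=G(n,p),\quad d=np,\quad \sigma_n^2=\frac{8\,n(\log d)^2}{d^3}.$$

*Then, on a suitable probability space,*

$$\alpha(G)=\lfloor \mu_n+\sigma_nZ_n+R_n\rfloor .$$

*Here $\mu_n$ is deterministic, $Z_n$ has mean $0$ and variance $1$ and converges in distribution to $\mathcal N(0,1)$, and $\mathbb E R_n^2=o(1+\sigma_n^2)$.*

**Corollary 2.**

1. *If $n\ll m\ll n^{5/4}\log n$, respectively $1/n\ll p\ll(\log n/n)^{2/3}$, then $\operatorname{Var}\alpha(G)\sim\sigma_n^2$ and $(\alpha(G)-\mathbb E\alpha(G))/\sigma_n\to\mathcal N(0,1)$ in distribution.*
2. *If $m/n\to\infty$, then $\alpha(G(n,m))$ is concentrated on two consecutive values if and only if $m/(n^{5/4}\log n)\to\infty$. Otherwise it is not concentrated on any interval of bounded length.*

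For example, $\alpha(G(n,n\log n))$ is asymptotically normal with standard deviation asymptotic to $\sqrt{2n}\,(\log\log n/\log n)^2$. The proof shows that the fluctuations come from the number of edges in $G(n,p)$, and from the number of two-edge paths in $G(n,m)$. We do not obtain a limit law for fixed $d$.

**Method.** As in [1], we study concentration without computing the centre $\mu_n$. Moment calculations are used only to get a crude division of the large independent sets into clusters (Section 2), of the kind studied in [7, 8, 11]. The proof then has three steps.

* We give $\alpha$ a fractional part that records the number of optimal clusters. The resulting quantity decreases at an almost constant rate as edges are added (Section 3).
* We bound the discrete derivatives of $\alpha$ after a small resampling of the edges. A crude bound is improved to the natural order by an iteration that uses vertex symmetry (Sections 4 and 5).
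* We insert these bounds into the variance formula behind Chatterjee's link between chaos and superconcentration [6]. The resulting upper bound matches the variance explained by two-edge paths (Section 6).

Besides Chernoff bounds, the Hoeffding decomposition and the Efron–Stein inequality [9], the proof of Theorem 1 uses two published results.

**(A)** (Boucheron, Lugosi and Massart [5].) The independence number of a binomial random graph is self-bounding under vertex exposure. Hence, for $u>0$,
$$\mathbb P(|\alpha-\mathbb E\alpha|\ge u)\le2\exp\big(-u^2/(2\mathbb E\alpha+u)\big).$$

**(B)** (Hall [13, Theorem 1].) Let $e_1,\dots,e_m$ be i.i.d. Let $\kappa$ be a symmetric square-integrable kernel with $\mathbb E[\kappa(e_1,e_2)\mid e_1]=0$. Both may depend on $m$. Put $\kappa^*(e,f)=\mathbb E[\kappa(e,e_1)\kappa(f,e_1)]$. If
$$\mathbb E\kappa^{*2}+m^{-1}\mathbb E\kappa^4=o\big((\mathbb E\kappa^2)^2\big),$$
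then $\sum_{i<j}\kappa(e_i,e_j)$, divided by its standard deviation, converges in distribution to $\mathcal N(0,1)$.

## 2. Set-up and clusters

Let $e_1,e_2,\dots$ be independent uniform elements of $[n]^2$, called *draws*. Let $G_j$ be the simple graph formed by the first $j$ draws, ignoring loops and repetitions. For a vertex set $I$, we write $e\subset I$ if $e$ is not a loop and has both ends in $I$.

Until Section 7, $d=2m/n\to\infty$ and $d\le2\sqrt n$. Define $a\in(0,1)$ by $da/2=\log(\mathrm e/a)$, and set
$$L=da/2,\qquad k=an,\qquad b=a^2/L,\qquad \varepsilon=d^{-1/10},\qquad\delta=d^{-1/20}.$$
Then $L\sim\log d$, $ma^2=kL$, and $\varepsilon^2k\ge n^{2/5}$ for large $n$.

We write $x\lesssim y$ for $x\le Cy$ with $C$ absolute. An event is *negligible* if its probability is $O(n^{-C})$ for every $C$. Our graph parameters are polynomially bounded, so we ignore negligible events in moment estimates.

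Let $F(G)$ be the intersection of all maximum independent sets of $G$. For a function $g$ of graphs, put $D_eg(G)=g(G+e)-g(G)$. Then
$$D_e\alpha(G)=-\mathbf 1\{e\subset F(G)\}.\tag{1}$$

An independent set is *large* if it has at least $(1-4\varepsilon)k$ vertices. A graph is *separated* if it has the following properties.

* **(S1)** Its independence number is at most $(1+3\varepsilon)k$.
* **(S2)** Any two large independent sets share at most $\delta k$ or at least $(1-\delta)k$ vertices.
* **(S3)** There are no vertex sets $C\subseteq U$ such that no vertex of $C$ has a neighbour in $U$, $|C|+|U|\ge2(1-4\varepsilon)k$, and $\delta k\le|U\setminus C|\le5\delta k$.

Adding edges or deleting vertices preserves these properties. A graph is *good* if it is separated and $\alpha\ge(1-3\varepsilon)k$.

**Lemma 3.** *Outside a negligible event, for all $j$ with $|j-m|\le\varepsilon m$, the graph $G_j$ is good and*

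* **(S4)** *no set of at most $\delta k$ vertices contains more than $k$ of the first $j$ draws.*

*Proof.* A given set of $B$ ordered pairs contains none of the first $j$ draws with probability at most $\exp(-(1-\varepsilon)LB/k)$. There are at most $\exp(xk(L+\log(1/x)))$ vertex sets of size $xk$. Define
$$\psi(x)=x\log\frac1x+2(1-x)\log\frac1{1-x}-x(1-x)L,\qquad x_0=d^{-1/4}.$$
By convexity, $\log(1/x)\le(1-x)\log(1/x_0)/(1-x_0)$ on $[x_0,1]$. Hence $\psi(x)\le-x(1-x)L/5$ on $[x_0,1-x_0]$, and $\psi\lesssim x_0L$ on $[0,1]$.

We bound the expected number of violations of each property. There are only polynomially many choices of set sizes.

For (S1), the expected number of independent sets of size $\lceil(1+3\varepsilon)k\rceil$ is at most $\exp(-\varepsilon Lk)$.

For (S2), consider two sets of size $(1+O(\varepsilon))k$ sharing $xk$ vertices, where $\delta\le x\le1-\delta$. They forbid $(2-x^2+O(\varepsilon))k^2$ ordered pairs. The expected number of such pairs of independent sets is at most $\exp(k\psi(x)+O(\varepsilon Lk))\le\exp(-\delta Lk/6)$.

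For (S3), let $|U\setminus C|=xk$. Keeping $U\setminus C$ fixed, shrink $C$ to size $ck$ with $c=1-x/2+O(\varepsilon)$. The logarithm of the expected count, divided by $k$, is at most
$$L(c+x-c^2-2cx)+x\log(1/x)+O(\delta+\varepsilon L)\le-xL/3 .$$

Property (S4) fails with probability at most $\exp(O(\delta Lk))(\mathrm e j\delta^2a^2/k)^k\le \mathrm e^{-k}$.

For the lower bound on $\alpha$ we follow Frieze [10]. A Poisson number of draws with mean $(1+2\varepsilon)m$ gives a binomial random graph $G^*$ with non-edge probability $\mathrm e^{-\gamma}$, where $\gamma=2(1+2\varepsilon)L/k$. Outside a negligible event, $G^*$ contains all the graphs $G_j$ under consideration. Let $\ell=\lfloor k/(1+2\varepsilon)\rfloor$, so that $\gamma\ell/2\le L$. The second moment method and Stirling's formula give
$$\frac1{\mathbb P(\alpha(G^*)\ge\ell)}\le\sum_{i=0}^{\ell}\frac{\binom\ell i^2}{\binom ni}\,\mathrm e^{\gamma i^2/2}\le\sum_{i=0}^\ell \mathrm e^{\ell\psi(i/\ell)+O(ak+\log n)}\le \mathrm e^{o(\varepsilon^2k)}.$$
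By (A), this forces $\mathbb E\alpha(G^*)\ge\ell-\varepsilon k/2$. By (A) again, the event $\alpha(G^*)<(1-3\varepsilon)k$ is negligible. ∎

In a separated graph, sharing more than $\delta k$ vertices is an equivalence relation on large independent sets. Its classes are the *clusters*. The *core* of a cluster is the intersection of its largest members. The next proof adapts an argument of Hajnal [12].

**Lemma 4.** *In a separated graph, let $C$ and $U$ be the intersection and the union of the largest members of a cluster. Then $|U\setminus C|<\delta k$. In particular, $|C|\ge(1-2\delta)k$.*

*Proof.* Let these members have size $\ell$, and add them one at a time. We show that the current intersection $C$ and union $U$ satisfy $|C|+|U|\ge2\ell$ and $|U\setminus C|<\delta k$. This is clear for one member.

Let $J$ be the next member. The set $C\cup(J\cap U)$ is independent. If it had more than $\ell$ vertices, it would belong to the cluster, since it contains $C$. This is impossible, so
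$$|C\setminus J|\le|J\setminus U|\le2\delta k.$$
Thus $|C|+|U|$ does not decrease, and $|U\setminus C|$ stays below $5\delta k$. By (S3) it stays below $\delta k$. ∎

If $G$ is separated and has a large independent set, let $N(G)$ be the number of clusters containing a maximum independent set. Otherwise put $N(G)=1$. For good $G$,
$$|F(G)|=(1+O(\delta))k\ \text{ if }N(G)=1,\qquad |F(G)|\le\delta k\ \text{ if }N(G)\ge2.\tag{2}$$

## 3. A fractional part for the independence number

Let $\mathcal H_i=1+\frac12+\dots+\frac1i$, and put $M=\lceil L^{10}/a\rceil$ and $y=\mathcal H_M+1=L+O(\log L)$. Define
$$X(G)=\alpha(G)+\frac{\mathcal H_{\min(N(G),M)}}{y}.$$
Then $\alpha=\lfloor X\rfloor$. A random edge destroys each optimal cluster with probability about $a^2$, and losing one of $N$ clusters lowers $\mathcal H_N$ by $1/N$. This makes the drift of $X$ almost constant.

A *window* is a set of at least $1/b$ consecutive integers within distance $\varepsilon m/2$ of $m$. Note that $d\le1/b\le d^2=o(\varepsilon m)$.

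**Proposition 5.**

(a) *The average of $\mathbb P(N(G_j)=1)$ over any window is $O(\log L/L)$.*

(b) *If $j,j'$ are within distance $\varepsilon m/4$ of $m$, then*
$$\|X(G_j)-X(G_{j'})-b(j'-j)\|_2\lesssim L^{-1/4}(1+b|j'-j|).$$

*Proof.* **Step 1: the average of $\mathbb P(N(G_j)>M)$ over a window is $O(L^{-10})$.**

Let $G_i^+$ be formed by $i$ draws on $[n+1]$, where $|i-m|\le\varepsilon m/2+2d$, and let $v=n+1$. By symmetry and (S1) for $G_i^+-v$,
$$\mathbb P(v\in F(G_i^+))\le\mathbb E\alpha(G_i^+)/(n+1)\lesssim a.$$
Each draw contains $v$ with probability $q=(2n+1)/(n+1)^2$. Condition on exactly $u$ draws containing $v$, where $|u-d|\le2\varepsilon d$. Then $H=G_i^+-v$ is distributed as $G_{i-u}$. The neighbours of $v$ lie among $u$ independent uniform vertices of $H$.

If $N(H)>M$, choose maximum independent sets from $M$ different clusters. The $u$ vertices miss any one of these sets with probability $(1+o(1))\mathrm e^{-2L}=\Theta(a^2)$. They miss any two with probability $O(a^4)$. Since $Ma^2\to0$, Bonferroni's inequality shows that they miss at least one with probability $\gtrsim Ma^2$. In that case $v\in F(G_i^+)$. Therefore
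$$\sum_{|u-d|\le2\varepsilon d}\mathbb P(\mathrm{Bin}(i,q)=u)\,\mathbb P(N(G_{i-u})>M)\lesssim\frac1{Ma}\le L^{-10}.$$

Sum this over all $i$ within distance $2d$ of the window. The number of such $i$ is at most five times the length of the window. For $j$ in the window, the coefficient of $\mathbb P(N(G_j)>M)$ is
$$\sum_{|u-d|\le2\varepsilon d}\binom{j+u}{u}q^u(1-q)^j.$$
This is at least the probability that a negative binomial variable with mean $(j+1)q/(1-q)$ and variance $O(d)$ lies within $2\varepsilon d$ of $d$. The mean is within $\varepsilon d$ of $d$, so this probability tends to $1$. Step 1 follows.

**Step 2.** Put $M_0=1/(aL^{10})$. Call a good graph *poor* if $N=1$ and fewer than $M_0$ clusters contain a set of size $\alpha-1$. We claim that $\mathbb P(G_j\text{ is poor})\lesssim L^{-10}$ for each $j$ in a window.

Suppose that $G_j$ is poor and that vertex $n$ lies in $F(G_j)$. Then $H=G_j-n$ is separated, $\alpha(H)=\alpha(G_j)-1$, and $N(H)<M_0$. Moreover, for one of the $N(H)$ optimal clusters of $H$, vertex $n$ has no neighbour in its core.

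Condition on which draws join $n$ to another vertex, and on the values of all other draws. The number $u$ of the former has distribution $\mathrm{Bin}(j,2(n-1)/n^2)$, and their other ends are independent and uniform. Symmetry, (2) and Lemma 4 give
$$\frac a2\,\mathbb P(G_j\text{ poor})\le\mathbb P(G_j\text{ poor},\ n\in F(G_j))\le M_0\,\mathbb E\big(1-(1-2\delta)a\big)^u\lesssim M_0a^2.$$
This proves the claim.

**Step 3: one new draw.** Fix a good graph $G$, let $e$ be a new draw, and put $\Delta=X(G)-X(G+e)\in[0,2]$. Write $N=N(G)$. Let $K$ be the number of optimal clusters whose core contains $e$. Then
$$\mathbb EK=(1+O(\delta))Na^2,\qquad\mathbb EK(K-1)\le N^2\delta^2a^2.$$
If $K<N$, then $\alpha$ is unchanged and $N$ decreases by $K$. If $K=N$, then $\alpha$ decreases by one.

Suppose that $2\le N\le M$. If $K\le N/2$, then
$$y\Delta=\mathcal H_N-\mathcal H_{N-K}=K/N+O\big(K(K-1)/N^2\big),$$
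and this is at most $1$. The event $K>N/2$ has probability $O(\delta^2a^2)$. Hence
$$\mathbb E\Delta=b\big(1+O(\log L/L)\big),\qquad\mathbb E\Delta^2\lesssim b/L.\tag{3}$$

Suppose that $N=1$ and $G$ is not poor. Then $\Delta=0$ unless $e\subset F(G)$. Choose independent sets of size $\alpha-1$ from at least $M_0-1$ other clusters, one from each. Given $e\subset F(G)$, each of them contains $e$ with probability $O(\delta^2)$. By Markov's inequality, $N(G+e)\ge M_0/3$ with conditional probability $1-O(\delta^2)$. In that case $y\Delta=O(\log L)$. Hence
$$\mathbb E\Delta\lesssim b\log L,\qquad\mathbb E\Delta^2\lesssim b(\log L)^2/L.\tag{4}$$

If $N>M$, the argument for (3) still gives upper bounds. If $G$ is poor, then $\mathbb P(\Delta\ne0)\lesssim a^2$. In both cases
$$\mathbb E\Delta+\mathbb E\Delta^2\lesssim bL.\tag{5}$$

**Step 4: summation.** Let $\Delta_j=X(G_j)-X(G_{j+1})$. By Steps 1–3, the average of $\mathbb E\Delta_j$ over a window of length $w$ is $O(b\log L)$. The expected decrease of $\alpha$ over the window is therefore at most $1+O(wb\log L)\lesssim wb\log L$. A step from a good graph with $N=1$ lowers $\alpha$ with probability at least $a^2/2$. This proves (a).

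Combining (a), Steps 1 and 2, and (3)–(5), we get, over any window,
$$\operatorname{avg}_j\mathbb E\big(\mathbb E[\Delta_j\mid G_j]-b\big)^2\lesssim b^2L^{-1/2},\qquad\operatorname{avg}_j\mathbb E\Delta_j^2\lesssim bL^{-1/2}.$$
For (b), assume $j<j'$ and place $[j,j')$ in a window of length $w=\max(j'-j,\lceil1/b\rceil)$. Split $\sum_{j\le i<j'}(\Delta_i-b)$ into its predictable part and a martingale. Their $L^2$ norms are $O(wbL^{-1/4})$ and $O(\sqrt{wb}\,L^{-1/4})$ respectively. This proves (b). ∎

## 4. Resampling

Let $G=G_j$. Obtain $G'$ by resampling each of the $j$ draws independently with probability $t$. Let $g$ be a function of graphs, with Hoeffding decomposition $g(G_j)=\sum_{B\subseteq[j]}g_B$. Define
$$\|g\|_{t,j}^2=\mathbb E\,g(G)g(G')=\sum_B(1-t)^{|B|}\,\mathbb Eg_B^2.$$
This is a seminorm. It is non-increasing in $t$, and $|g|\le h$ implies $\|g\|_{t,j}\le\|h\|_{t,j}$. Put
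$$r=\lceil L^{1/10}/b\rceil,\qquad V=1+\max_{m-200\le j\le m+r}\operatorname{Var}\alpha(G_j),\qquad t_0=\varepsilon/2,\qquad s=s(t)=tma^2.$$
Note that $r\le d^2=o(\varepsilon m)$. Call an independent set of a graph $H$ *near-maximum* if its size is at least $\alpha(H)-200$.

The next lemma says that resampling destroys near-optimal clusters. Its bound involves the unknown quantity $V$, which will be absorbed in Section 6.

**Lemma 6.** *Let $m-200\le j\le m+r$ and $0<t\le t_0$. There is a function $\xi\in[0,1]$ of the draws of $G$, with $\mathbb E\xi\lesssim V/s^2$, that has the following property. Given these draws, for every near-maximum independent set $I$ of $G$, the probability that $G'$ has a near-maximum independent set $J$ with $|I\cap J|>\delta k$ is at most $\xi$.*

*Proof.* Condition on the draws of $G$. Pass from $G$ to $G'$ in two phases. First delete $R\sim\mathrm{Bin}(j,t)$ uniformly chosen draws, one at a time, reaching a graph $G^\circ$. Then add $R$ new draws.

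Let $\mathcal E$ be the event that $G$, $G^\circ$ and $G'$ are good, that $G$ satisfies (S4), and that $j-R\ge(1-\varepsilon)m$. Unconditionally, its complement is negligible. If $G$ is not good or fails (S4), put $\xi=1$. Otherwise follow the quantity
$$\lambda(H)=\max\{|J|:J\text{ is independent in }H,\ |J\cap I|\ge k/2\}$$
along the path, with $\max\emptyset=0$. Initially $\lambda(G)\le\alpha(G)$.

*Deletions.* Suppose the current graph $H$ is separated and has at least $m/2$ draws. Suppose that deleting the draw $uv$ raises $\lambda$, with witness $J$. Then $J-u$ and $J-v$ are both largest members of the cluster of $I$ in $H$. So $\lambda$ rises by exactly one, and $u,v$ lie in the set $U\setminus C$ of Lemma 4. By (S4), the next deletion raises $\lambda$ with probability at most $2k/m=2b$.

*Additions.* Suppose $G^\circ$ is separated. An addition never raises $\lambda$. While $\lambda\ge(1-4\varepsilon)k$, the sets attaining $\lambda$ are the largest members of one cluster. By Lemma 4, the next draw lies in its core, and so lowers $\lambda$, with probability at least $a^2/2$.

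Compare the numbers of rises and falls with $\mathrm{Bin}(j,2tb)$ and $\mathrm{Bin}(j,ta^2/2)$, stopping if one of the stated conditions fails. These binomials have means $o(s)$ and $(1+o(1))s/2$. By Chernoff bounds, outside an event of conditional probability $2\mathrm e^{-cs}$, where $c>0$ is absolute, $\mathcal E$ implies
$$\lambda(G')<(1-4\varepsilon)k\quad\text{or}\quad\lambda(G')\le\alpha(G)-s/4.$$

On $\mathcal E$, a set $J$ as in the statement is large. It satisfies $|I\cap J|\ge k/2$ by (S2) for $G^\circ$. Hence $\lambda(G')\ge|J|\ge\alpha(G')-200$, and the first alternative is impossible. We may therefore take $\xi$ to be the minimum of $1$ and
$$\mathbb P(\mathcal E^c\mid e_1,\dots,e_j)+2\mathrm e^{-cs}+\mathbb P\big(\alpha(G)-\alpha(G')+200\ge s/4\mid e_1,\dots,e_j\big).$$
Since $G$ and $G'$ have the same distribution, $\mathbb E(\alpha(G)-\alpha(G')+200)^2\lesssim V$. Markov's inequality gives $\mathbb E\xi\lesssim V/s^2$. ∎

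## 5. Bounds on derivatives

Choose a uniformly random total order of the subsets of $[n]$. Let $I(G)$ be the first maximum independent set of $G$ in this order. Then
$$e\not\subset I(G)\quad\Longrightarrow\quad I(G+e)=I(G).\tag{6}$$

Let $T$ be a set of edges of $K_n$, covering $v(T)$ vertices. A *scheme* for $T$ is an ordering $f_1,\dots,f_h$ of $T$ together with sets $T_i\subseteq\{f_1,\dots,f_{i-1}\}$. The scheme is *realised* in $G$ if $f_i\subset I(G+T_i)$ for every $i$. Let $A_T(G)$ be the probability, over the random order, that some scheme for $T$ is realised in $G$.

Choosing the vertices in order of first appearance shows that at most $\alpha(G)^{v(T)}$ injective relabellings of a given scheme are realised in $G$. So, for $T$ of bounded size,
$$\sum_{T'\cong T}A_{T'}(G)\lesssim\alpha(G)^{v(T)}.\tag{7}$$

The functions $A_T$ dominate both the derivatives of $\alpha$ and each other's derivatives.

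**Lemma 7.** *For edges $e,f_1,\dots,f_h$ of $K_n$,*
$$|D_eA_T|\le A_{T\cup\{e\}},\qquad|D_{f_1}\cdots D_{f_h}\alpha|\le2^hA_{\{f_1,\dots,f_h\}}.$$

*Proof.* If $e\in T$, then $A_T(G+e)=0$ and the first inequality is clear. Otherwise fix the order, and suppose that a scheme for $T$ is realised in exactly one of $G$ and $G+e$. Let $i$ be least with $I(G+T_i)\ne I(G+e+T_i)$. By (6), $e\subset I(G+T_i)$.

If the scheme is realised in $G$, append $e$ to it, with associated set $T_i$. If it is realised in $G+e$, insert $e$ just before $f_i$, with associated set $T_i$, and add $e$ to the sets associated with $f_i,\dots,f_h$. Either way we obtain a scheme for $T\cup\{e\}$ realised in $G$. Averaging over the order gives the first inequality.

For the second, $D_fD_f=-D_f$ lets us assume that the $f_i$ are distinct. Let $T=\{f_1,\dots,f_h\}$. The derivative has absolute value at most $2^h$. Suppose that, for some order, no scheme for $T$ is realised. Take a maximal $S\subsetneq T$, possibly empty, that has a realised scheme. For each $S'\subseteq S$, no edge of $T\setminus S$ lies in $I(G+S')$. Hence $\alpha(G+S'+S'')=\alpha(G+S')$ for all $S''\subseteq T\setminus S$, and the derivative vanishes. ∎

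**Lemma 8.** *Let $g$ be a function of graphs. Let $g'$ be obtained from $g$ by a vertex permutation that fixes every vertex outside a set $Y$. Then, for a uniform draw $e$,*
$$\|g-g'\|_{t,j}^2\le(1-t)\,j\;\mathbb E_e\Big[\mathbf 1\{e\text{ meets }Y\}\,\|D_e(g-g')\|_{t,j-1}^2\Big].$$

*Proof.* Let $\Pi_i$ average over independent uniform replacements, within $Y$, of those ends of the $i$th draw that lie in $Y$. The $\Pi_i$ are commuting orthogonal projections. Their product $\Pi$ satisfies $\Pi g=\Pi g'$. Put $h=g-g'$, so that $\Pi h=0$.

Let $\mathsf T$ multiply each Hoeffding component $h_B$ by $(1-t)^{|B|/2}$. In each coordinate it is a linear combination of the identity and the expectation, so it commutes with every $\Pi_i$. Hence
$$\|h\|_{t,j}^2=\|(1-\Pi)\mathsf Th\|_2^2\le\sum_i\|(1-\Pi_i)\mathsf Th\|_2^2=j(1-t)\|(1-\Pi_j)\mathsf T'h\|_2^2,$$
where $\mathsf T'$ acts only on the first $j-1$ draws.

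Write $h(G_j)=h(G_{j-1})+D_{e_j}h(G_{j-1})$. The contraction $1-\Pi_j$ annihilates functions that do not depend on $e_j$. It also annihilates functions supported on the event that $e_j$ misses $Y$. The lemma follows. ∎

**Proposition 9.** *Let $T$ have at most three edges and cover at least $v$ vertices, where $v\le4$. For $m-3\le j\le m+r$ and $0<t\le t_0$,*
$$\|A_T\|_{t,j}^2\lesssim a^{2v}+a^vL^{100}V/s^2.$$

*Proof.* Define
$$\beta_i(v)=a^{2v}+(\delta L)^i(\delta a)^v+L^ia^vV/s^2,$$
which is decreasing in $v$. We prove by induction on $i=0,\dots,100$ that
$$\|A_T\|_{t,j}^2\lesssim\beta_i(v(T))\quad\text{whenever }|T|\le103-i\text{ and }m-103+i\le j\le m+r.\tag{8}$$
The case $i=100$ suffices, because $(\delta L)^{100}\le a^4$. In the rest of the proof, $v=v(T)$.

*Base case.* By the triangle inequality, it suffices to treat the probability that one fixed scheme is realised. Its squared seminorm is the probability that this same scheme is realised in both $G$ and $G'$, using independent orders. That probability is the same for all $(1+o(1))n^v$ injective relabellings of the scheme.

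First count the relabellings realised in both graphs for which every intersection $I(G+T_l)\cap I(G'+T_l)$ has size at most $\delta k$. Choose the vertices in order of first appearance. Each lies in such an intersection, and that intersection is determined by the earlier choices. So there are at most $(\delta k)^v$ of these relabellings.

Next, at most $\alpha(G)^v$ relabellings are realised in $G$. The sets $I(G+T_l)$ and $I(G'+T_l)$ are near-maximum in $G$ and $G'$. By Lemma 6, each of these relabellings has an intersection larger than $\delta k$ with conditional probability at most $|T|\xi$.

Taking expectations and dividing by the number of relabellings gives $O((\delta a)^v+a^vV/s^2)$.

*Inductive step.* Let $T'$ range over the copies of $T$ that are vertex-disjoint from $T$. By (7) and Lemma 3, the average of the $A_{T'}$ has seminorm $O(a^v)$. So
$$\|A_T\|_{t,j}^2\lesssim a^{2v}+\max_{T'}\|A_T-A_{T'}\|_{t,j}^2.$$
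Apply Lemma 8 with $Y$ the vertex set of $T\cup T'$. With probability $O(1/n)$, the draw $e$ has exactly one end in $Y$. Then both $T\cup\{e\}$ and $T'\cup\{e\}$ cover at least $v+1$ vertices. With probability $O(1/n^2)$, it has both ends in $Y$. Lemma 7 and (8) for $i$ give
$$\|A_T\|_{t,j}^2\lesssim a^{2v}+d\,\beta_i(v+1)+\frac dn\,\beta_i(v)\lesssim\beta_{i+1}(v).$$
The last step uses $da=2L$, $da^2\le1$ and $d/n\le\delta$. ∎

## 6. The variance and the Gaussian limit

We first smooth $\alpha$ to remove the effect of rounding. Let $\mathsf Qg(G)=\mathbb E_e\,g(G+e)$, and put
$$\mathsf M=\frac1r\sum_{i=0}^{r-1}\mathsf Q^i,\qquad W=\mathsf M\alpha,\qquad\eta=ab,\qquad\sigma^2=\frac{2m^2\eta^2}{n}=2na^4.$$
The operator $\mathsf Q$ commutes with each $D_e$. By the Hoeffding decomposition,
$$\|\mathsf Qg\|_{t,j}\le\|g\|_{t,j+1}.\tag{9}$$

A *cherry* is a pair of edges sharing exactly one vertex. Let $\bar h$ be the average of $D_eD_fW$ over all cherries $\{e,f\}$ in $K_n$.

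**Lemma 10.**

(a) *There is a deterministic $c_n$ with $\|W(G_m)-X(G_m)-c_n\|_2=o(1)$. Moreover, $V\lesssim1+\operatorname{Var}W(G_m)$.*

(b) $\|\bar h(G_{m-2})-\eta\|_2=o(\eta)$.

*Proof.* (a) Since $b\to0$ and $rb\to\infty$, we have, uniformly in real $x$,
$$\frac1r\sum_{i<r}\lfloor x-bi\rfloor=x+c_n+o(1),\qquad c_n=-\frac{b(r-1)+1}2.$$
By Proposition 5, $X(G_{m+i})=X(G_m)-bi+z_i$ with $\|z_i\|_2\lesssim L^{-3/20}$, for $-200\le i\le r$. For $0<\theta<1$ and real $x,z$,
$$\lfloor x-\theta\rfloor-2|z|/\theta\le\lfloor x+z\rfloor\le\lfloor x+\theta\rfloor+2|z|/\theta.$$
Taking $\theta=L^{-1/20}$ shows that $r^{-1}\sum_{i=0}^{r-1}\alpha(G_{m+i})$ is within $o(1)$ of $X(G_m)+c_n$ in $L^2$. Conditioning on $G_m$ gives the first claim. The second follows from the first, the bound on $z_i$, and $|\alpha-X|\le1$.

(b) For distinct vertices $u,v,w$, the derivative $D_{uv}D_{uw}\alpha$ takes the following values.

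* It is $1$ if $u,v,w\in F$.
* It is $-1$ if $u\in F$, $v,w\notin F$, and every maximum independent set contains $v$ or $w$.
* It is $0$ otherwise.

There are at most $2|F|(\alpha-|F|)^2$ triples of the second kind. Indeed, a fixed maximum independent set contains one of $v,w$. Once that vertex is chosen, fix a maximum independent set omitting it. This set contains the other vertex.

In a good graph, (2) shows that this count is $O(\delta k^3)$. By (1) and (2), the average of $D_eD_f\alpha$ over cherries is therefore
$$(|F|/n)^3+O(\delta a^3)=a(\alpha-\mathsf Q\alpha)+O(\delta a^3).$$
Applying $\mathsf M$ gives $\bar h=a(\alpha-\mathsf Q^r\alpha)/r+o(\eta)$ in $L^2$. By Proposition 5,
$$\|(\alpha-\mathsf Q^r\alpha)(G_{m-2})-rb\|_2=O(1)=o(rb).$$
This proves (b). ∎

**Proposition 11.** $\operatorname{Var}W(G_m)\le(1+o(1))\sigma^2+o(1)$.

*Proof.* Let $e,e'$ be independent draws. The Hoeffding decomposition and symmetry in the draws give
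$$\operatorname{Var}W(G_m)=\int_0^1\varphi(t)\,dt,$$
where
$$\varphi(t)=\sum_{B\ne\emptyset}|B|(1-t)^{|B|-1}\mathbb EW_B^2=\frac m2\,\mathbb E_{e,e'}\|D_eW-D_{e'}W\|_{t,m-1}^2.$$
We split the integral at $t_1=1/(\delta ma^2)\le t_0$.

**The range $t\le t_1$.** By (1), (2) and Lemma 6, for $m-1\le j\le m+r$,
$$\mathbb E_e\|D_e\alpha\|_{t,j}^2\le\frac{\mathbb E|F(G)\cap F(G')|^2}{n^2}\lesssim a^2\Big(\delta^2+\min\big\{\mathbb P(N(G_j)=1),\,V/s^2\big\}\Big).$$
By (9), convexity and Proposition 5(a),
$$\varphi(t)\lesssim ma^2\big(\delta^2+\min\{\log L/L,\,V/s^2\}\big).$$
Substituting $s=tma^2$ gives
$$\int_0^{t_1}\varphi(t)\,dt\lesssim\delta+\sqrt{V\log L/L}=o(V).\tag{10}$$

**The range $t\ge t_1$.** Put $\zeta=\zeta(t)=L^{100}V/s(\min(t,t_0))^2$. Then
$$\int_{t_1}^1ma^2\zeta\,dt\le L^{100}V\Big(\delta+\frac1{t_0^2kL}\Big)\lesssim L^{100}\delta V.\tag{11}$$
Combine Lemma 7, Proposition 9, (9) and monotonicity in $t$. If $h\le3$ and the edges $f_1,\dots,f_h$ cover at least $v$ vertices, where $v\le4$, we get
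$$\|D_{f_1}\cdots D_{f_h}W\|_{t,m-h}^2\lesssim a^{2v}+a^v\zeta.\tag{12}$$

Take two cherries $\{e,f\}$ and $\{\tilde e,\tilde f\}$, and apply Lemma 8 with $Y$ the union of their vertex sets. By (12),
$$\|D_eD_fW-D_{\tilde e}D_{\tilde f}W\|_{t,m-2}^2\lesssim d(a^8+a^4\zeta)+\frac dn(a^6+a^3\zeta)\lesssim\delta a^6+La^3\zeta.$$
Average over the second cherry and use Lemma 10(b). Since $\delta a^6=o(\eta^2)$, every cherry satisfies, uniformly in $t$,
$$\|D_eD_fW\|_{t,m-2}\le(1+o(1))\eta+O\big(\sqrt{La^3\zeta}\big).\tag{13}$$

Now let $e,e'$ have four distinct ends, forming a set $Y$. Suppose the draw $f$ has exactly one end in $Y$, which happens with probability at most $8/n$. Then $f$ forms a cherry with one of $e,e'$ and is disjoint from the other. Use (13) for the former and (12) with $v=4$ for the latter. The inequality $(x+z)^2\le(1+1/L)x^2+(1+L)z^2$ gives
$$\|D_f(D_eW-D_{e'}W)\|_{t,m-2}^2\le(1+o(1))\eta^2+O(L^2a^3\zeta).$$
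For draws $f$ with both ends in $Y$, use (12) with $v=2$. Lemma 8 yields
$$\|D_eW-D_{e'}W\|_{t,m-1}^2\le(1-t)\frac{8m}n\Big((1+o(1))\eta^2+O(L^2a^3\zeta)\Big)+O\Big(\frac m{n^2}(a^4+a^2\zeta)\Big).$$

The draws $e,e'$ fail to have four distinct ends with probability $O(1/n)$. By (12), this case contributes $O(d(a^4+a^2\zeta))$ to $\varphi(t)$. Since $ma/n=L$, we obtain
$$\varphi(t)\le(2+o(1))(1-t)\sigma^2+O(L^3ma^2\zeta)+O(d^2a^4).$$

Integrate, using (10), (11) and $L^{103}\delta\to0$. This gives
$$\operatorname{Var}W(G_m)\le(1+o(1))\sigma^2+o(V).$$
The bound $V\lesssim1+\operatorname{Var}W(G_m)$ from Lemma 10(a) completes the proof. ∎

For a draw $e=(u,v)$, put $x_e=\mathbf 1_u+\mathbf 1_v-\frac2n\mathbf 1\in\mathbb R^n$. Let $\kappa(e,f)=\langle x_e,x_f\rangle$. This is the number of coincidences between an end of $e$ and an end of $f$, minus $4/n$. Define
$$S=\sum_{i<j\le m}\kappa(e_i,e_j),$$
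a centred count of the two-edge paths among the draws.

**Proposition 12.** *We have $\operatorname{Var}(\eta S)\sim\sigma^2$ and $\eta S/\sigma\to\mathcal N(0,1)$ in distribution. Moreover,*
$$\|X(G_m)-\mathbb EX(G_m)-\eta S\|_2=o(1+\sigma).$$

*Proof.* The vector $x_e$ has mean zero and covariance $\frac2n(\mathrm{Id}-\frac1n\mathbf 1\mathbf 1^{\mathsf T})$. Thus $\kappa$ has conditional mean zero in each variable, $\mathbb E\kappa^2\sim4/n$, and $\kappa^*=(2/n)\kappa$. Also $\mathbb E\kappa^4=O(1/n)$. Since $m/n\to\infty$, Hall's theorem (B) applies. Finally, $\operatorname{Var}S\sim2m^2/n$. This proves the first two claims.

Because $\kappa$ has conditional mean zero in each variable,
$$\operatorname{Cov}(W(G_m),S)=\binom m2\,\mathbb E_{e,f}\big[\kappa(e,f)\,\mathbb E D_eD_fW(G_{m-2})\big].$$
Loops contribute nothing to the outer expectation. Cherries have probability $(4+o(1))/n$, so by Lemma 10(b) they contribute $(4+o(1))\eta/n$.

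For the other pairs, Lemma 7, (7) and symmetry give $|\mathbb ED_eD_fW|\lesssim a^{v(\{e,f\})}$. Disjoint pairs have $\kappa=-4/n$ and contribute $O(a^4/n)$. Equal edges contribute $O(a^2/n^2)$. Both terms are $o(\eta/n)$.

Hence $\operatorname{Cov}(W(G_m),\eta S)=(1+o(1))\sigma^2$. By Proposition 11,
$$\operatorname{Var}(W(G_m)-\eta S)\le(1-2+1+o(1))\sigma^2+o(1)=o(1+\sigma^2).$$
Lemma 10(a) lets us replace $W$ by $X$. ∎

## 7. Proofs of the main results

**Proof of Theorem 1 for $G(n,m)$.** Let $\Gamma_i$ be formed by the first $i$ distinct edges among the draws. Then $(\Gamma_i)$ is the usual random graph process, and $\Gamma_m$ is distributed as $G(n,m)$. Let $K_j$ be the number of edges of $G_j$. Then $G_j=\Gamma_{K_j}$, and $K_j$ is independent of $(\Gamma_i)$.

We have $j-O(j/n+j^2/n^2)\le\mathbb EK_j\le j$, and $\mathbb EK_j$ increases in steps of at most one. So there is $m'=m+O(d^2)$ with $|\mathbb EK_{m'}-m|\le1$.

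Resampling one draw changes $K_{m'}$ by at most one. It does so only if the old or the new draw is a loop or repeats another edge, which has probability $O(d/n)$. By the Efron–Stein inequality, $\mathbb E(K_{m'}-m)^2\lesssim d^2$.

Apply Sections 2–6 with $m'$ in place of $m$. Both $\Gamma_m$ and $G_{m'}$ contain $G_{\lceil(1-\varepsilon)m'\rceil}$. So both have independence number at most $2k$, outside a negligible event. By (1), a step of the process from a graph with $\alpha\le2k$ and $o(n^2)$ edges lowers $\alpha$ with probability $O(a^2)$. Condition on $K_{m'}$ and compare with $\mathrm{Bin}(|K_{m'}-m|,O(a^2))$. This gives
$$\mathbb E\big(\alpha(\Gamma_m)-\alpha(G_{m'})\big)^2\lesssim da^2+d^2a^4=o(1).$$

We have $\alpha(G_{m'})=\lfloor X(G_{m'})\rfloor$ and $\sigma^2=2na^4\sim32n(\log d)^4/d^4$. The theorem now follows from Proposition 12, with $\mu_n=\mathbb EX(G_{m'})$ and $Z_n=S/\sqrt{\operatorname{Var}S}$. ∎

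**Proof of Theorem 1 for $G(n,p)$.** Put $\nu=-\frac{n^2}2\log(1-p)$. Let $\Lambda$ be Poisson with mean $\nu$, independent of the draws. Then $G_\Lambda$ is distributed as $G(n,p)$.

Apply Sections 2–6 with $m=\lfloor\nu\rfloor$, so that $2m/n\sim np$. Then
$$b^2m=\frac{na^3}{L}\sim\frac{8n(\log d)^2}{d^3}=\sigma_n^2,\qquad\sigma^2=2na^4=o(\sigma_n^2).$$
The event $|\Lambda-m|>\varepsilon m/4$ is negligible. Apply Proposition 5(b) conditionally on $\Lambda$, and then Proposition 12. We get
$$\|X(G_\Lambda)-\mathbb EX(G_m)+b(\Lambda-\nu)\|_2\lesssim L^{-1/4}(1+b\sqrt m)+\sigma+o(1)=o(1+\sigma_n).$$
Take $\mu_n=\mathbb EX(G_m)$ and $Z_n=(\nu-\Lambda)/\sqrt\nu$. ∎

**Proof of Corollary 2.** In part 1 we have $\sigma_n\to\infty$. So Theorem 1 gives $\|\alpha(G)-\mu_n-\sigma_nZ_n\|_2=o(\sigma_n)$, and both claims follow.

In part 2, the range $m>n^{3/2}/2$ is covered by [3, Theorem 1], which gives two-point concentration for all $m>n^{5/4+\epsilon}$. In the remaining range, $\sigma_n\to0$ if and only if $m/(n^{5/4}\log n)\to\infty$.

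If $\sigma_n\to0$, then with high probability $\alpha\in\{\lfloor\mu_n-\frac12\rfloor,\lfloor\mu_n+\frac12\rfloor\}$. Otherwise $\sigma_n$ is bounded away from $0$ along a subsequence, and there $Z_n+R_n/\sigma_n\to\mathcal N(0,1)$. Along this subsequence, the probability that $\alpha$ lies in any given interval of bounded length stays bounded away from $1$. ∎
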